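\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbf B}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\cH}{\mathcal C_{\mathcal H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newenvironment{keywords}{\par\noindent\textbf{Keywords:}\ }{\par\vspace{1em}}

\title{Inverse Heat Source and Coefficient Problems with Data at the Initial Time: the Gevrey Threshold for Uniqueness}
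\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies whether the factor $f$ of a heat source $R(x,t)f(x)$, or a potential $p(x)$, is determined by the lateral Cauchy data of a single solution with known initial value. The Bukhgeim--Klibanov method gives uniqueness when the solution is known at a positive time, and the case of the initial time has remained open. We show that uniqueness fails for smooth data, and that the exact threshold is the Gevrey order $2$ in time. If $R$ is of order $2$ and $R(\cdot,0)$ does not vanish, then $f$ is determined by the temperature on any boundary patch and the flux on a subset of it, which may have Hausdorff dimension less than $d-1$. If the boundary temperature is of order $2$ and the initial value does not vanish, then the complete flux determines $p$. For every order larger than $2$ and in every dimension, both statements are false, even with Cauchy data on the whole boundary and arbitrarily close to constant data. The main ingredient on the positive side is an elliptic extension of the solution at $t=0$, built from its time derivatives at positive times by propagation of smallness.
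\end{abstract}

\begin{keywords}
heat equation; inverse source problem; inverse coefficient problem; single measurement; Gevrey class; propagation of smallness
\end{keywords}

\section{Introduction}

Let $T>0$, $d\ge1$, and let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary. Let $L=\dv(A\nabla\,\cdot\,)-p$, where $A(x)$ is smooth, symmetric and positive definite on $\overline\Omega$ and $p\in L^\infty(\Omega)$ is real. We consider
\begin{equation}\label{source}
\begin{cases}
\partial_tu-Lu=R(x,t)f(x),&(x,t)\in\Omega\times(0,T),\\
u(x,0)=0,&x\in\Omega,
\end{cases}
\end{equation}
where $R$ is known and $f$ is unknown. Let $\Sigma\subset\partial\Omega$ be relatively open and $\Gamma\subset\Sigma$.

\begin{problem}[Source problem with data at the initial time]\label{P1}
Assume that $R(\cdot,0)$ does not vanish on $\overline\Omega$. Do $u|_{\Sigma\times(0,T)}$ and $\partial_\nu u|_{\Gamma\times(0,T)}$ determine $f$?
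\end{problem}

Sources of this form appear when one subtracts two solutions of
\begin{equation}\label{coef}
\begin{cases}
\partial_tu_i-\Delta u_i+p_i(x)u_i=0,&(x,t)\in\Omega\times(0,T),\\
u_i(x,0)=a(x),&x\in\Omega,
\end{cases}
\qquad i=1,2.
\end{equation}

\begin{problem}[Coefficient problem with data at the initial time]\label{P2}
Assume that $a$ does not vanish on $\overline\Omega$, that $u_1=u_2$ on $\Sigma\times(0,T)$, and that $\partial_\nu u_1=\partial_\nu u_2$ on $\Gamma\times(0,T)$. Is $p_1=p_2$?
\end{problem}

These problems describe an experiment that starts from a known state and is then observed only on the boundary. The classical theory treats a different situation, in which the solution is known throughout $\Omega$ at some time $t_0\in(0,T)$. There the method of Bukhgeim and Klibanov \cite{BK} gives uniqueness from any boundary patch under finite smoothness assumptions, and Imanuvilov and Yamamoto \cite{IY98} proved Lipschitz stability. The parabolic Carleman estimate is used on both sides of $t_0$, and the argument breaks down for $t_0=0$. This case is a long-standing open problem, even for $\Gamma=\Sigma=\partial\Omega$; see \cite{Isakov,Yam09,IY24} for discussions.

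The known results for $t_0=0$ need extra structure. Klibanov \cite{Kli} treated the Cauchy problem in $\R^d$ by passing to a wave equation through Reznitskaya's Gaussian transform. Imanuvilov and Yamamoto \cite{IY24} adapted this to bounded domains with the homogeneous Neumann condition, under a geometric condition on $\Gamma$, and also treated a special class of sources. In \cite{IY23} they allowed an arbitrary patch, again with the homogeneous Neumann condition, for initial values whose eigenfunction coefficients decay fast enough to permit a reduction to an elliptic equation. For $R=g(t)$, a Volterra equation reduces Problem~\ref{P1} to the homogeneous heat equation \cite{Yam93,CY}.

Recently, Li, Li and Zhou \cite{LLZ} obtained stability for $R=g(t)$ from the flux on sets of low Hausdorff dimension. Building on Chen, Liu and Liu \cite{CLL}, they recover the trace of an elliptic extension from the time derivatives of the flux at a fixed positive time. After an odd reflection, they apply the propagation of smallness for gradients of Logunov and Malinnikova \cite{LM}. Elliptic extensions of parabolic solutions go back to Landis and Oleinik \cite{LO} and Lin \cite{Lin}.

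We apply the mechanism of \cite{LLZ} to $\partial_t^ku$ at times of size $1/k$. In the limit it produces an elliptic extension at $t=0$ itself, where the Bukhgeim--Klibanov idea becomes available. The construction needs $R$ to be of Gevrey order $2$ in time, and a counterexample shows that this restriction belongs to the problem. Our results are as follows.

\begin{enumerate}[label=IP\arabic*.,itemsep=0pt,leftmargin=3.5em]
\item \emph{Source problem (Theorems~\ref{T1} and~\ref{T2}):} uniqueness holds for all $R$ of Gevrey order $\sigma$ in time if and only if $\sigma\le2$. No convexity condition is needed, and nothing is prescribed outside $\Sigma$.
\item \emph{Coefficient problem (Theorems~\ref{T3} and~\ref{T4}):} with complete data, uniqueness holds for all domains and all boundary temperatures of Gevrey order $\sigma$ in time if and only if $\sigma\le2$.
\end{enumerate}
In particular, both problems have a negative answer in the $C^\infty$ category.

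\subsection{Notations and function spaces}

We write $H^{2,1}(\Omega_T)=L^2(0,T;H^2(\Omega))\cap H^1(0,T;L^2(\Omega))$. For a Banach space $Y$ and $\sigma\ge1$, the class $\GG^\sigma(Y)$ consists of those $F\in C^\infty([0,T];Y)$ for which there is $C$ with
$$
\sup_{0\le t\le T}\norm{\partial_t^kF(t)}_Y\le C^{k+1}(k!)^\sigma,\qquad k\ge0.
$$
By $\GG^\sigma(C^\infty)$ we mean the intersection of the classes $\GG^\sigma(C^l)$, $l\ge0$. The Hausdorff content of a set $E$ is
$$
\cH^q(E)=\inf\Big\{\sum_jr_j^q:\ E\subset\bigcup_jB(x_j,r_j)\Big\}.
$$
The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Main results on the source problem}

Let $c_{d+1}\in(0,1)$ be the dimensional constant in Proposition~\ref{known}(i) below.

\begin{hypothesis}[Observation set]\label{H}
The set $\Gamma\subset\Sigma$ is compact, and $\cH^q(\Gamma)>0$ for some $q\ge0$ with $q>d-1-c_{d+1}$.
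\end{hypothesis}

Every nonempty boundary patch contains such a set. For $d\ge2$ the set $\Gamma$ may have zero surface measure.

\begin{theorem}[Uniqueness for order $2$]\label{T1}
Assume Hypothesis~\ref{H}. Let $f\in L^\infty(\Omega)$ and $R\in\GG^2(L^\infty(\Omega))$, with $|R(\cdot,0)|\ge c>0$. If $u\in H^{2,1}(\Omega_T)$ solves \eqref{source} and
$$
u=0\ \text{ on }\Sigma\times(0,T),\qquad\partial_\nu u=0\ \text{ on }\Gamma\times(0,T),
$$
then $f=0$ in $\Omega$.
\end{theorem}

Since the source is bounded, $\nabla u$ is continuous up to $\Sigma\times(0,T)$. The condition on $\Gamma$ therefore has a pointwise meaning.

\begin{theorem}[Non-uniqueness above order $2$]\label{T2}
Let $L=\Delta$, $\sigma>2$, $m\in\mathbb N$ and $\eta>0$, and let $B\Subset\Omega$ be a ball. There exist $R\in\GG^\sigma(C^\infty(\overline\Omega))$, a nonzero $f\in C_c^\infty(\Omega)$, and a solution $u\in C^\infty(\overline\Omega\times[0,T])$ of \eqref{source} such that
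$$
\norm{R-1}_{C^m(\overline\Omega\times[0,T])}<\eta,\qquad\supp u\subset\overline B\times[0,T].
$$
Moreover, $R$ is real analytic in $t$ for $t>0$.
\end{theorem}

\begin{remark}[Why the order $2$ appears]
The elliptic extension of a function $F(t)$ is the series $\sum_j(-1)^js^{2j}\partial_t^jF/(2j)!$. It has a positive radius of convergence exactly when the derivatives obey a Gevrey bound of order $2$. In Theorem~\ref{T1} such a bound is assumed only for $R$. The main task is to derive it for $u$ at $t=0$ from the vanishing of the data.
\end{remark}

\subsection{Main results on the coefficient problem}

\begin{theorem}[Non-uniqueness above order $2$]\label{T3}
Let $\Omega$ be the unit ball of $\R^d$, and let $\sigma>2$, $m\in\mathbb N$ and $\eta>0$. There exist real functions $a,p_1\in C^\infty(\overline\Omega)$ with $p_1\not\equiv0$, and solutions $u_1,u_2\in C^\infty(\overline\Omega\times[0,T])$ of \eqref{coef} with $p_2=0$, such that
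$$
u_1=u_2,\qquad\partial_\nu u_1=\partial_\nu u_2\qquad\text{on }\partial\Omega\times[0,T],
$$
and the $C^m$ norms of $p_1$, $u_1-1$ and $u_2-1$ are less than $\eta$. The potential $p_1$ vanishes to infinite order on $\partial\Omega$. The solution $u_1$, and hence the common boundary temperature, belongs to $\GG^\sigma(C^\infty)$ and is real analytic in $t$ for $t>0$.
\end{theorem}

\begin{theorem}[Uniqueness for order $2$]\label{T4}
Let $u_1,u_2$ be as in Problem~\ref{P2}, with $|a|\ge c>0$. Then $p_1=p_2$ in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $\Gamma=\Sigma=\partial\Omega$, $p_i\in C^\infty(\overline\Omega)$, $u_i\in C^\infty(\overline\Omega\times[0,T])$, and $u_1|_{\partial\Omega}\in\GG^2(C^\infty(\partial\Omega))$.
\item Hypothesis~\ref{H} holds, $p_i\in L^\infty(\Omega)$, $u_i\in H^{2,1}(\Omega_T)$, and $u_1\in\GG^2(L^\infty(\Omega))$.
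\end{enumerate}
\end{theorem}

\begin{remark}[Scope of the results]
Case \textup{(b)} applies, for instance, when $u_1$ satisfies the homogeneous Neumann condition and the coefficients of $a$ in the eigenbasis of $-\Delta+p_1$ are $O(e^{-\rho\sqrt{|\lambda_j|}})$ for some $\rho>0$, however small. We do not decide the remaining special case of Problem~\ref{P2} in which the boundary condition is homogeneous, $\Gamma$ is an arbitrary patch, and $a$ is merely smooth. Stability estimates are not considered here.
\end{remark}

\subsection{Organization}

Section~\ref{S2} contains the elliptic estimates. Section~\ref{S3} constructs the Taylor coefficients of the solution at $t=0$, and Section~\ref{S4} proves Theorem~\ref{T1}. Section~\ref{S5}, which is independent of these sections, proves Theorems~\ref{T2} and~\ref{T3}. Section~\ref{S6} proves Theorem~\ref{T4}.

\section{Elliptic estimates from thin sets}\label{S2}

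\subsection{Notation and basic estimates}

Let $B_r\subset\R^d$ and $\BB_r\subset\R^{d+1}$ be the balls of radius $r$ about the origin, and write $X=(x,s)\in\R^d\times\R$. In Sections~\ref{S2} and~\ref{S3} we work with
\begin{equation}\label{L0}
L_0=\varrho^{-1}\dv(A\nabla\,\cdot\,),\qquad
P=\partial_s^2+L_0=\varrho^{-1}\dv_X(\mathbf A\nabla_X\,\cdot\,),\qquad
\mathbf A=\operatorname{diag}(A,\varrho).
\end{equation}
Here the function $\varrho(x)$ and the symmetric matrix $A(x)$ are Lipschitz and uniformly positive on $B_4$. Equations are understood in the weak sense. We use three known results.

\begin{proposition}\label{known}
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $c_{d+1}\in(0,1)$ with the following property. Let $q'>d-c_{d+1}$ and let $E'\subset\BB_1$ satisfy $\cH^{q'}(E')\ge m'>0$. If $PH=0$ in $\BB_4$, then
$$
\sup_{\BB_1}|\nabla H|\le C\big(\sup_{E'}|\nabla H|\big)^\theta\big(\sup_{\BB_4}|\nabla H|\big)^{1-\theta}.
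$$
The constants $C$ and $\theta\in(0,1)$ depend only on $d,q',m'$ and the ellipticity and Lipschitz bounds.
\item Let $l\ge2$ be an integer. If $W$ is $C^1$ near $0$ and $|W|+|PW|=O(|X|^{l-1/2})$, then $W=Q+O(|X|^{l+1/2})$, where $Q$ is a homogeneous polynomial of degree $l$, possibly zero.
\item Let $\mathbf A(0)=I$. There are $r_1,C>0$ and a weight $\varphi=\varphi(|X|)$ with $\varphi(0)=0$ and $C^{-1}\le\varphi'\le C$, such that
$$
\int\big(\tau\varphi^{1-2\tau}|\nabla v|^2+\tau^3\varphi^{-1-2\tau}v^2\big)\,dX\le C\int\varphi^{2-2\tau}|Pv|^2\,dX
$$
for all $\tau\ge C$ and all $v\in H^2$ with compact support in $\BB_{r_1}\setminus\{0\}$.
\end{enumerate}
\end{proposition}

Part (i) is due to Logunov and Malinnikova \cite{LM}; see also \cite[Proposition~2.1]{LLZ}. Part (ii) is the pointwise Schauder estimate of Bers \cite{Bers} and Han \cite{Han}. Part (iii) is the Carleman estimate of Escauriaza and Vessella \cite{EV}; see also \cite{NRT}.

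We call a closed set $E\subset\R^d$ \emph{thick at $0$} if there are $m_0>0$ and $q\ge0$, with $q>d-1-c_{d+1}$, such that
\begin{equation}\label{good}
\cH^q(E\cap\overline B_{r/2})\ge m_0r^q
\end{equation}
for arbitrarily small $r$. Radii $r\le1/8$ satisfying \eqref{good} are called \emph{good}. Throughout Sections~\ref{S2} and~\ref{S3}, the set $E$ is thick at $0$. In particular $0\in E$.

\subsection{Propagation of smallness with a source}

The first lemma is the lifting argument of \cite[Section~2]{LLZ} with a right-hand side added.

\begin{lemma}\label{prop}
There are $C>0$ and $\theta\in(0,1)$ such that the following holds for every good $r$. Let $U\in C^1(\overline\BB_{8r})$ satisfy $U=|\nabla U|=0$ on $(E\times\R)\cap\BB_{8r}$, and let $\epsilon=r^2\norm{PU}_{L^\infty(\BB_{8r})}$ be finite. Then
$$
\sup_{\BB_r}\big(|U|+r|\nabla U|\big)\le C\epsilon^\theta\big(\epsilon+\sup_{\BB_{8r}}|U|\big)^{1-\theta}.
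$$
\end{lemma}

\begin{proof}
Rescale to $r=1$, which only improves the Lipschitz bounds. Let $V\in H_0^1(\BB_8)$ solve $PV=PU$, and put $H=U-V$. Elliptic estimates give
$$
\sup_{\BB_8}|V|+\sup_{\BB_4}|\nabla V|\le C\epsilon,\qquad
\sup_{\BB_4}|\nabla H|\le C\big(\epsilon+\sup_{\BB_8}|U|\big).
$$
On $E'=(E\cap\overline B_{1/2})\times[-\frac12,\frac12]$ we have $|\nabla H|\le C\epsilon$. The product of a Frostman measure with Lebesgue measure shows that $\cH^{q+1}(E')\ge cm_0$; see \cite[Lemma~2.2]{LLZ}. Proposition~\ref{known}(i) now bounds $\nabla H$, and hence $\nabla U$, on $\BB_1$. The bound for $U$ follows because $U(0)=0$.
\end{proof}

\subsection{Uniqueness for an inequality with a trace term}

The next lemma is a thin-set form of the Bukhgeim--Klibanov argument.

\begin{lemma}\label{BK}
Let $W$ be $C^1$ in a ball about $0\in\R^{d+1}$. Suppose that, in this ball, $W=|\nabla W|=0$ on $E\times\R$ and
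\begin{equation}\label{trace}
|PW(x,s)|\le C|W(x,0)|.
\end{equation}
Then $W=0$ near $0$.
\end{lemma}

\begin{proof}
Put $M(r)=\sup_{\BB_r}|W|$. By \eqref{trace}, $|PW|\le CM(r)$ in $\BB_r$. Lemma~\ref{prop} therefore gives
\begin{equation}\label{nodoubling}
M(r)\le Cr^{2\theta}M(8r)\qquad\text{for all small good }r.
\end{equation}
We claim that $M(r)=O(r^{l-1/2})$ for all $l\ge2$. For $l=2$ this holds because $W\in C^{1,1/2}_{\rm loc}$ and $W(0)=|\nabla W(0)|=0$. If it holds for $l$, Proposition~\ref{known}(ii) gives $W=Q+O(|X|^{l+1/2})$. If $Q\ne0$, then $M(r)$ is comparable to $r^l$, which contradicts \eqref{nodoubling}. Thus $Q=0$, and the claim holds for $l+1$. By interior estimates, $\nabla W$ also vanishes to infinite order at $0$.

After a linear change of $x$ and a dilation of $s$, we may assume $\mathbf A(0)=I$; this preserves \eqref{trace}. Decrease $r_1$ so that $W$ is defined near $\overline\BB_{r_1}$. Let $\chi\in C_c^\infty(\BB_{r_1})$ be radial and nonincreasing, with $\chi=1$ on $\BB_{r_1/2}$. Because of the infinite order vanishing, Proposition~\ref{known}(iii) applies to $v=\chi W$ by approximation.

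Since $\chi(x,s)\le\chi(x,0)$ and $\varphi(|X|)\ge\varphi(|x|)$, we have
\begin{align*}
\int\varphi^{2-2\tau}|\chi PW|^2\,dX
&\le C\int\varphi(|x|)^{2-2\tau}v(x,0)^2\,dx
\le C\int\big|\partial_s(\varphi^{2-2\tau}v^2)\big|\,dX\\
&\le C\int\big(\varphi^{1-2\tau}|\nabla v|^2+\tau\varphi^{-1-2\tau}v^2\big)\,dX.
\end{align*}
For large $\tau$ this is absorbed by the left side of the Carleman estimate. The commutator $[P,\chi]W$ is bounded and supported in $|X|\ge r_1/2$. Hence $\int\varphi^{-1-2\tau}v^2\,dX\le C\varphi(r_1/2)^{2-2\tau}$. Letting $\tau\to\infty$ gives $W=0$ in $\BB_{r_1/2}$.
\end{proof}

\section{From positive times to the initial time}\label{S3}

In this section $F\in\GG^2(L^\infty(B_4))$, and $u\in H^{2,1}(B_4\times(0,T))$ satisfies
\begin{equation}\label{local}
\partial_tu-L_0u=F,\qquad u(\cdot,0)=0,\qquad u=|\nabla u|=0\ \text{ on }(E\cap B_4)\times(0,T/2].
\end{equation}

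\subsection{The elliptic extension at positive times}

We begin with an interior estimate, which uses only the equation.

\begin{lemma}\label{deriv}
The map $t\mapsto u(t)\in C^1(\overline B_1)$ is smooth on $(0,T/2]$, and there are $C,\mu>0$ such that
$$
\norm{\partial_t^ku(t)}_{C^1(\overline B_1)}\le C^{k+1}t^{-\mu}\big(k!\,t^{-k}+(k!)^2\big),\qquad k\ge0,\quad0<t\le T/2.
$$
\end{lemma}

\begin{proof}
Let $Q=B_\rho\times(t_1,T)$ and $Q'=B_{\rho-\alpha}\times(t_1+\beta,T)$, where $3\le\rho\le4$ and $\alpha\le1$. The local energy estimates give
$$
\norm{\partial_tv}_{L^2(Q')}\le C(\alpha^{-2}+\beta^{-1})\norm v_{L^2(Q)}+C\norm{(\partial_t-L_0)v}_{L^2(Q)}.
$$
The coefficients do not depend on $t$. Using difference quotients, we may therefore apply this to $u,\partial_tu,\dots,\partial_t^{k-1}u$ in turn. We start from $B_4\times(t/4,T)$ and take $\alpha=1/k$, $\beta=t/(4k)$. With $D=C(k^2+k/t)$ and $\norm{\partial_t^jF}_{L^\infty}\le C^{j+1}k^{2j}$ for $j<k$, we obtain
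$$
\norm{\partial_t^ku}_{L^2(B_3\times(t/2,T))}\le CD^k+\sum_{j<k}D^{k-1-j}C^{j+1}k^{2j}\le C^{k+1}\big(k!\,t^{-k}+(k!)^2\big).
$$
It remains to apply the interior $L^2$ to $C^1$ estimate for $(\partial_t-L_0)\partial_t^ku=\partial_t^kF$ on parabolic cylinders of radius $c\sqrt t$. This costs a fixed power of $t$.
\end{proof}

Following \cite[Section~3]{LLZ}, define for $k\ge0$ and $0<t\le T/2$
\begin{equation}\label{Ukt}
U_{k,t}(x,s)=\sum_{j=0}^\infty\frac{(-1)^js^{2j}}{(2j)!}\,\partial_t^{k+j}u(x,t).
\end{equation}
We have $(k+j)!\le2^{k+j}k!\,j!$ and $(j!)^2\le(2j)!$. Hence the series converges in $C^1(\overline B_1\times[-s_0,s_0])$ for some $s_0\in(0,1]$ independent of $k$ and $t$. Termwise differentiation gives
\begin{equation}\label{PU}
PU_{k,t}=-\sum_{j=0}^\infty\frac{(-1)^js^{2j}}{(2j)!}\,\partial_t^{k+j}F(x,t).
\end{equation}
For $8r\le s_0$, the same two inequalities give
\begin{equation}\label{Ubounds}
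\sup_{\BB_{8r}}|U_{k,t}|\le C^{k+1}t^{-\mu}\big(k!\,t^{-k}e^{Cr^2/t}+(k!)^2\big),\qquad
\norm{PU_{k,t}}_{L^\infty(\BB_{8r})}\le C^{k+1}(k!)^2.
\end{equation}
By \eqref{local}, $U_{k,t}$ and its gradient vanish for $x\in E$.

\subsection{Taylor coefficients at the initial time}

The following proposition is the main step. It is a parabolic relative of the propagation of time analyticity for waves \cite{Leb}.

\begin{proposition}\label{jets}
There are $r,C>0$ and functions $v_j\in Y:=C^1(\overline B_r)$, $j\ge0$, such that
$$
v_0=0,\qquad v_{j+1}=L_0v_j+\partial_t^jF(\cdot,0)\ \text{ in }B_r,\qquad\norm{v_j}_Y\le C^{j+1}(j!)^2,
$$
and $v_j=|\nabla v_j|=0$ on $E\cap B_r$.
\end{proposition}

\begin{proof}
\emph{Step 1. The $k$-th derivative at times of size $1/k$.}
Let $0<\gamma\le\min\{1,T/2\}$ and put $t_k=\gamma/k$ for $k\ge1$. Let $r$ be a good radius with $8r\le s_0$ and $r^2\le\gamma$. For $t\in[t_{k+1},t_k]$ we have $k!\,t^k\le\gamma^k$ and $r^2/t\le k+1$. Thus \eqref{Ubounds} gives
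$$
\frac{t^k}{k!}\sup_{\BB_{8r}}|U_{k,t}|\le C^{k+1}t^{-\mu},\qquad
\frac{t^k}{k!}\norm{PU_{k,t}}_{L^\infty(\BB_{8r})}\le C^{k+1}\gamma^k.
$$
Since $U_{k,t}(\cdot,0)=\partial_t^ku(t)$, Lemma~\ref{prop} yields
$$
\frac{t^k}{k!}\norm{\partial_t^ku(t)}_Y\le r^{-1}t^{-\mu}C_1^{k+1}\gamma^{\theta k},
$$
where $C_1$ and $\theta$ do not depend on $\gamma$ or $r$. We take $C_1$ larger than the Gevrey constant of $F$. Now fix $\gamma$ with $C_1\gamma^\theta\le1/200$, and then fix $r$. For $k\ge1$ and $t_{k+1}\le t\le t_k$ we obtain
\begin{equation}\label{diag}
\frac{t^k}{k!}\Big(\norm{\partial_t^ku(t)}_Y+\sup_{[0,T]}\norm{\partial_t^kF}_{L^\infty}\Big)\le C\,100^{-k}.
\end{equation}

\emph{Step 2. Convergence of the Taylor polynomials.}
For $z\in\mathbb C$ set
$$
\Pi_k(z)=\sum_{j<k}\partial_t^ju(t_k)\frac{(z-t_k)^j}{j!}.
$$
Differentiating a Taylor polynomial with respect to its base point gives
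$$
\Pi_{k+1}(z)-\Pi_k(z)=\partial_t^ku(t_{k+1})\frac{(z-t_{k+1})^k}{k!}-\int_{t_{k+1}}^{t_k}\partial_t^ku(t)\frac{(z-t)^{k-1}}{(k-1)!}\,dt.
$$
If $|z|\le2t_k$ and $t\in[t_{k+1},t_k]$, then $|z-t|\le5t$. By \eqref{diag}, the $Y$ norm of this difference is at most $Ck\,20^{-k}\le Ce^{-k}$. Cauchy's inequalities give
\begin{equation}\label{cauchy}
\norm{(\Pi_{k+1}-\Pi_k)^{(j)}(z)}_Y\le Cj!\,(k/\gamma)^je^{-k},\qquad|z|\le t_k.
\end{equation}
Therefore $v_j=\lim_{k\to\infty}\Pi_k^{(j)}(0)$ exists in $Y$. Since $\sum_kk^je^{-k}\le C2^jj!$, we have $\norm{v_j}_Y\le C^{j+1}(j!)^2$. The vanishing on $E$ passes to the limit.

\emph{Step 3. The recursion.}
By \eqref{cauchy} with $j=1$, the derivative $\Pi_k'$ is bounded on $[0,t_k]$ uniformly in $k$. Hence $\Pi_k(0)-u(t_k)=\Pi_k(0)-\Pi_k(t_k)\to0$. Since $u(t_k)\to0$ in $L^2$, we get $v_0=0$.

Let $S_k$ be the Taylor polynomial of $F$ at $t_k$ of degree $k-1$. The equation gives
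$$
L_0\Pi_k(z)+S_k(z)-\Pi_k'(z)=\partial_t^ku(t_k)\frac{(z-t_k)^{k-1}}{(k-1)!}.
$$
Fix $j$ and differentiate $j$ times at $z=0$. By \eqref{diag}, the right side is at most a power of $k$ times $100^{-k}$. By Taylor's formula and \eqref{diag}, so is $S_k^{(j)}(0)-\partial_t^jF(0)$. Letting $k\to\infty$ gives the recursion.
\end{proof}

\section{Inverse source from Hausdorff boundary flux}\label{S4}

We first combine the two preceding sections into a local statement.

\begin{proposition}\label{locuniq}
Assume \eqref{local} with $F=Rf$, where $f\in L^\infty(B_4)$, $R\in\GG^2(L^\infty(B_4))$ and $|R(\cdot,0)|\ge c>0$. If $E$ is thick at $0$, then $u=0$ in $B_r\times(0,T/2]$ for some $r>0$.
\end{proposition}

\begin{proof}
With $v_j$ from Proposition~\ref{jets}, the series
$$
W(x,s)=\sum_{j=0}^\infty\frac{(-1)^js^{2j}}{(2j)!}\,v_{j+1}(x)
$$
converges in $C^1$ near the origin. It vanishes with its gradient for $x\in E$. The recursion gives
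$$
W(x,0)=R(x,0)f(x),\qquad
PW=-f(x)\sum_{j=0}^\infty\frac{(-1)^js^{2j}}{(2j)!}\,\partial_t^{j+1}R(x,0).
$$
Thus $|PW|\le C|f(x)|\le C|W(x,0)|$ for small $s$. By Lemma~\ref{BK}, $W=0$ near the origin, so $f=0$ in some ball $B_{r'}$.

Choose a good $r$ with $8r\le\min\{r',s_0\}$. By \eqref{PU}, $PU_{0,t}=0$ in $\BB_{8r}$ for every $t\in(0,T/2]$. Lemma~\ref{prop} gives $U_{0,t}=0$ in $\BB_r$, and hence $u(\cdot,t)=0$ in $B_r$.
\end{proof}

By translation and parabolic scaling, the proposition holds near any point at which $E$ is thick. It also holds for $L_0-p$ with $p$ bounded. Indeed, in a small ball there is a positive solution $\phi$ of $(L_0-p)\phi=0$, which lies in $W^{2,l}$ for all finite $l$. The function $u/\phi$ then satisfies \eqref{local} with $(\varrho,A,R)$ replaced by $(\phi^2\varrho,\phi^2A,R/\phi)$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $\cH^q(\Gamma)>0$, the density theorem for Hausdorff content \cite[2.10.19]{Fed} provides $x_0\in\Gamma$ with
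$$
\limsup_{r\to0}r^{-q}\,\cH^q(\Gamma\cap B(x_0,r))>0.
$$
Near $x_0$ we use boundary normal coordinates for the metric $A^{-1}$. In these coordinates $\Omega=\{x_d>0\}$ and $L=L_0-p$, where the matrix in \eqref{L0} has no mixed tangential-normal entries. Extend $\varrho$, this matrix, $p$ and $R$ evenly in $x_d$, and extend $u$ and $f$ oddly. The leading coefficients remain Lipschitz. Since $u=0$ on $\Sigma$, the extended function is an $H^{2,1}$ solution in a full neighbourhood of $x_0$. Its tangential derivatives vanish on $\Sigma$, so its full gradient vanishes on $\Gamma$. Proposition~\ref{locuniq} therefore applies at $x_0$.

Let $\omega$ be the largest open subset of $\Omega$ with $u=0$ on $\omega\times(0,T/2]$. We have just shown that $\omega\ne\emptyset$. If $\omega\ne\Omega$, then by connectedness there is an open ball in $\omega$ whose closure $E\subset\Omega$ contains a point $x_1\notin\omega$. The set $E$ is thick at $x_1$, with $q=d$. Proposition~\ref{locuniq} gives $x_1\in\omega$, a contradiction. Hence $Rf=0$ in $\Omega\times(0,T/2)$, and letting $t\to0$ gives $f=0$.
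\end{proof}

\begin{remark}
The dimension of $\Gamma$ enters only through Proposition~\ref{known}\textup{(i)}. If $L=\Delta$ and $\Sigma$ is flat, one can use instead the theorem for harmonic functions in \cite{Mal} or \cite{FG}. Theorem~\ref{T1} then holds for every $q>d-2$.
\end{remark}

\section{Non-uniqueness above the order two}\label{S5}

In this section $\Omega$ is the unit ball and all functions of $x$ are radial. We write $r=|x|$ and $y=1-r$, and a prime denotes $\partial_r$. We put $d\mu=r^{d-1}dr$ and denote by $\norm\cdot$ the norm of $L^2((0,1),d\mu)$.

We shall take $a=1+b$, with $b$ oscillating faster and faster near the boundary, and choose $p_1$ so that $a$ is a stationary solution. The free heat flow of $b$ produces an extremely small flux, because this flux is linear in $b$. The potential changes the Dirichlet-to-Neumann map by much more, because $b^2$ has a positive mean. A small change of the boundary temperature can then make the two fluxes equal.

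Fix an integer $k\ge2$ with $2+2/k\le\sigma$, and a large integer $M$. Fix $\chi\in C_c^\infty([0,1/4))$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1/8]$. For a large parameter $K$, put $\delta=K^{-M}$ and
\begin{equation}\label{defb}
\varepsilon(y)=\exp\Big(-\frac12\Big(\log\frac1y\Big)^{3/2}\Big),\qquad
b=\delta\chi(y)\varepsilon(y)\cos(Ky^{-k}),\qquad a=1+b,\qquad p_1=\frac{\Delta a}a.
\end{equation}
The function $\varepsilon$ is increasing and vanishes to infinite order at $0$. It is holomorphic and bounded for $0<|y|\le1/4$, $|\arg y|\le\pi/3$. Hence $b$ and $p_1$ are smooth and vanish to infinite order on $\partial\Omega$, and
\begin{equation}\label{smallb}
\norm b_{C^{M-1}}+\norm{p_1}_{C^{M-3}}\le C/K.
\end{equation}
Also $p_1\not\equiv0$, since $a$ is nonconstant and equals $1$ on $\partial\Omega$. Unless stated otherwise, constants below do not depend on $K$.

Let $\lambda=\tau^2$, where $|\arg\tau|\le\pi/3$ and $|\tau|$ is large. Let $\psi$ and $\psi_1$ solve
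$$
(\Delta-\lambda)\psi=0,\qquad(\Delta-p_1-\lambda)\psi_1=0,\qquad\psi=\psi_1=1\ \text{ on }\partial\Omega.
$$
Then $\psi_1=aw$, where $\dv(a^2\nabla w)=\lambda a^2w$. So both problems are uniquely solvable, and the solutions are holomorphic in $\lambda$. We need the two quantities
$$
N(\lambda)=\int_0^1b\psi\,d\mu,\qquad D(\lambda)=\psi_1'(1)-\psi'(1)=w'(1)-\psi'(1).
$$
The function $\psi$ is a multiple of $r^{1-d/2}I_{d/2-1}(\tau r)$. The Bessel asymptotics give, for complex $|y|\le1/4$,
\begin{equation}\label{bessel}
\partial_r^j\psi=\tau^jr^{-(d-1)/2}e^{-\tau y}\big(1+O(|\tau|^{-1})\big),\qquad j=0,1,2.
\end{equation}

\subsubsection*{Step 1. Two integral estimates}

Terms that oscillate are almost exponentially small in $\tau$.

\begin{lemma}\label{osc}
Let $j\in\{1,2\}$. Let $H$ be holomorphic for $0<|y|<1/4$, $|\arg y|<\pi/16$, and satisfy $|H(y)|\le C|\tau|^2e^{-c|\tau||y|}$ there. Then
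$$
\Big|\int_0^{1/4}\chi^jH\cos(jKy^{-k})\,dy\Big|\le C\,\frac\delta K\,\exp\big(-c|\tau|^{k/(k+1)}\big).
$$
\end{lemma}

\begin{proof}
Consider the two exponentials $e^{\pm ijKy^{-k}}$ separately. Integrating by parts $M+1$ times produces a factor $O(K^{-M-1})=O(\delta/K)$. It replaces $\chi^jH$ by $\widetilde H=(\partial_y\circ y^{k+1})^{M+1}(\chi^jH)$, with no boundary terms. By Cauchy's inequalities, $|\widetilde H|\le C|\tau|^2e^{-c|\tau||y|}$ on $(0,1/4)$ and on the sector $|y|\le1/16$, $|\arg y|\le\pi/32$. In that sector $\widetilde H$ is holomorphic.

Deform $[0,1/16]$ into a segment of the ray $\arg y=\mp\pi/(32k)$ followed by a circular arc. On the arc and on $[1/16,1/4]$ the exponential has modulus at most $1$, so these parts contribute $O(e^{-c|\tau|})$. On the ray its modulus is at most $e^{-c|y|^{-k}}$. The lemma follows from $|\tau||y|+|y|^{-k}\ge|\tau|^{k/(k+1)}$.
\end{proof}

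In particular, by \eqref{bessel},
\begin{equation}\label{Nbound}
|N(\lambda)|\le C\,\frac{\delta^2}K\,\exp\big(-c|\tau|^{k/(k+1)}\big).
\end{equation}
The term that does not oscillate is much larger. Put $\ell=\log|2\tau|$ and $e_\tau=\varepsilon(1/|2\tau|)^2=e^{-\ell^{3/2}}$.

\begin{lemma}\label{mean}
For $|\arg\tau|\le\pi/3$ and $|\tau|$ large,
$$
\Big|\int_0^{1/4}\chi^2\varepsilon^2e^{-2\tau y}\,dy\Big|\ge c\,\frac{e_\tau}{|\tau|},\qquad
\int_0^{1/4}\varepsilon^2e^{-|\tau|y/2}\,dy\le C\,\frac{e_\tau}{|\tau|^{1/2}}.
$$
\end{lemma}

\begin{proof}
Write $G(\xi)=\varepsilon(\xi/|2\tau|)^2=\exp(-(\ell-\log\xi)^{3/2})$ for $0<\xi\le|\tau|/2$. Then
\begin{equation}\label{G}
G(\xi)\le e_\tau\quad(\xi\le1),\qquad e_\tau\le G(\xi)\le e_\tau\,\xi^{2\sqrt\ell}\quad(\xi\ge1).
\end{equation}
The second claim follows, because $\int_1^\infty\xi^{2\sqrt\ell}e^{-\xi/4}d\xi\le\exp(C\sqrt\ell\log\ell)\le C|\tau|^{1/2}$.

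For the first claim, let $\vartheta=\arg\tau$ and rotate $[0,1/8]$ onto the ray $y=\xi/(2\tau)$, $\xi>0$. Up to an error $O(e^{-c|\tau|})$, the integral becomes
$$
\frac1{2\tau}\int_0^{|\tau|/4}G(\xi)\,\Theta(\xi)\,e^{-\xi}\,d\xi,\qquad
\Theta(\xi)=\exp\Big(-\frac{3i\vartheta}2\sqrt{\ell-\log\xi}+O\big((\ell-\log\xi)^{-1/2}\big)\Big).
$$
The factor $\Theta$ is bounded. By \eqref{G}, the ranges $\xi<1/\ell$ and $\xi>\ell$ contribute $o(e_\tau)$ to the last integral. On $[1/\ell,\ell]$ we have $\Theta=e^{-3i\vartheta\sqrt\ell/2}(1+o(1))$ uniformly, and $\int_{1/\ell}^\ell Ge^{-\xi}d\xi\ge e_\tau/3$. This proves the first claim.
\end{proof}

\subsubsection*{Step 2. The difference of the Dirichlet-to-Neumann maps}

\begin{lemma}\label{Dlower}
There are $\lambda_0,c>0$, independent of $K$, such that $|D(\lambda)|\ge c\,\delta^2e_\tau|\tau|$ whenever $|\lambda|\ge\lambda_0$ and $|\arg\lambda|\le2\pi/3$.
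\end{lemma}

\begin{proof}
Set $\varpi=\delta\varepsilon(y)e^{-|\tau|y/4}$ for $y<1/4$, and $\varpi=0$ otherwise. Since $\operatorname{Re}\tau\ge|\tau|/2$, \eqref{bessel} gives
\begin{equation}\label{rule}
\delta\varepsilon\,y^i\,|\partial_r^j\psi|\le C|\tau|^{j-i}\varpi,\qquad0\le i,j\le2,\quad0<y<1/4.
\end{equation}
We approximate $w$ using the first order corrector of homogenization theory \cite{BLP}:
$$
w_*=\psi+\kappa\psi',\qquad\kappa=-\frac{2\delta}{kK}\,\chi\,\varepsilon\,y^{k+1}\sin(Ky^{-k}).
$$
Recall that $\partial_r=-\partial_y$ and $k\ge2$. We have
$$
|\kappa|\le C\delta\varepsilon y^2,\qquad|\kappa'+2b|+b^2\le C\delta\varepsilon y.
$$
Together with \eqref{rule}, this gives
\begin{align}
a^2w_*'-\psi'&=\big(a^2(1+\kappa')-1\big)\psi'+a^2\kappa\psi''=O(\varpi),\label{res1}\\
\lambda(a^2w_*-\psi)&=-\lambda\kappa'\psi+O(|\tau|\varpi).\label{res2}
\end{align}

Let $v\in H_0^1(\Omega)$ be radial. Then $\int(\psi'v'+\lambda\psi v)\,d\mu=0$ and $\int a^2(w'v'+\lambda wv)\,d\mu=0$. Moreover,
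$$
-\int\lambda\kappa'\psi v\,d\mu=\int\lambda\kappa\Big(\psi v'+\psi'v+\frac{d-1}r\psi v\Big)d\mu=O\big(\norm\varpi(\norm{v'}+|\tau|\norm v)\big).
$$
Hence $z=w_*-w\in H_0^1(\Omega)$ satisfies
$$
\Big|\int a^2(z'v'+\lambda zv)\,d\mu\Big|\le C\norm\varpi\big(\norm{v'}+|\tau|\norm v\big).
$$
Take $v=\bar z$. Since $|\arg\lambda|\le2\pi/3$, the left side is at least $c(\norm{z'}^2+|\lambda|\norm z^2)$. Thus $\norm{z'}+|\tau|\norm z\le C\norm\varpi$. By \eqref{res1} and $\tau\kappa\psi'=O(\varpi)$, we conclude that
\begin{equation}\label{approx}
\norm{a^2w'-\psi'}+|\tau|\norm{w-\psi}\le C\norm\varpi.
\end{equation}

Green's formula gives $w'(1)=\int a^2(w'\psi'+\lambda w\psi)\,d\mu$ and $\psi'(1)=\int(w'\psi'+\lambda w\psi)\,d\mu$. Subtracting and using \eqref{rule} and \eqref{approx}, we obtain
\begin{align*}
D(\lambda)&=\int\big[(1-a^{-2})(a^2w')\psi'+\lambda(a^2-1)w\psi\big]d\mu\\
&=\int\big[(1-a^{-2})\psi'^2+\lambda(a^2-1)\psi^2\big]d\mu+O(|\tau|\norm\varpi^2).
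\end{align*}
Now $a^2-1=2b+b^2$ and $1-a^{-2}=2b-3b^2+O(\delta^2\varepsilon^2y)$. By \eqref{bessel} and \eqref{rule},
$$
D(\lambda)=2\int b\,(\psi'^2+\lambda\psi^2)\,d\mu-2\lambda\int_0^{1/4}b^2e^{-2\tau y}\,dy+O(|\tau|\norm\varpi^2).
$$
We have $2b^2=\delta^2\chi^2\varepsilon^2(1+\cos(2Ky^{-k}))$. Apply Lemma~\ref{osc} to the two oscillating terms, and use Lemma~\ref{mean} to bound $\norm\varpi^2$. This gives
$$
D(\lambda)=-\lambda\delta^2\int_0^{1/4}\chi^2\varepsilon^2e^{-2\tau y}\,dy+O\big(\delta^2e_\tau|\tau|^{1/2}\big)+O\big(\delta^2\exp(-c|\tau|^{k/(k+1)})\big).
$$
By Lemma~\ref{mean}, the first term has modulus at least $c\delta^2e_\tau|\tau|$. It dominates the other two when $|\tau|$ is large, uniformly in $K$.
\end{proof}

\subsubsection*{Step 3. The boundary temperature}

\begin{proof}[Proof of Theorem~\ref{T3}]
By \eqref{Nbound} and Lemma~\ref{Dlower}, the function $h=-N/D$ is holomorphic for $|\lambda|\ge\lambda_0$, $|\arg\lambda|\le2\pi/3$. Since $1/e_\tau=e^{\ell^{3/2}}$ grows more slowly than the exponential of any power of $|\tau|$,
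\begin{equation}\label{hbound}
|h(\lambda)|\le CK^{-1}\exp\big(-c|\lambda|^{k/(2k+2)}\big).
\end{equation}
Write $\mathcal L^{-1}\Psi(t)=(2\pi i)^{-1}\int_{\operatorname{Re}\lambda=\lambda_0}e^{\lambda t}\Psi(\lambda)\,d\lambda$, and let $\Delta_D$ be the Dirichlet Laplacian. Define
$$
u_1=a+\mathcal L^{-1}(h\psi_1),\qquad u_2=1+e^{t\Delta_D}b+\mathcal L^{-1}(h\psi).
$$

By elliptic regularity, each $C^l(\overline\Omega)$ norm of $\psi$ and $\psi_1$ grows at most polynomially in $\lambda$. So the two inverse transforms are smooth on $\overline\Omega\times\R$. They are real by conjugation symmetry. Moving the contour to the right shows that they vanish for $t\le0$. Bending it into the left half-plane shows that they are analytic for $t>0$. They belong to $\GG^\sigma(C^\infty)$ by \eqref{hbound} and the inequality
$$
\int_0^\infty\xi^j\exp\big(-c\,\xi^{k/(2k+2)}\big)\,d\xi\le C^{j+1}(j!)^{2+2/k}.
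$$
The function $b$ lies in the domain of every power of $\Delta_D$, so $e^{t\Delta_D}b$ is smooth up to $t=0$. Since $\Delta a=p_1a$, the functions $u_1,u_2$ are smooth solutions of \eqref{coef} with $p_2=0$. Both equal $1+\mathcal L^{-1}h$ on $\partial\Omega$.

By Green's formula, the Laplace transform of $\partial_\nu e^{t\Delta_D}b$ is $-N(\lambda)$. Also $\partial_\nu a=0$. Hence the Laplace transform of $\partial_\nu u_1-\partial_\nu u_2$ is $hD+N=0$, and the fluxes agree for all $t\ge0$.

Finally, take $M$ large in terms of $m$ and $d$. By \eqref{smallb}, the polynomial bound for $\norm{\psi_1}_{C^m}$ is then uniform in $K$. By \eqref{smallb} and \eqref{hbound}, the $C^m$ norms of $p_1$, $u_1-1$ and $u_2-1$ on $\overline\Omega\times[0,T]$ are $O(1/K)$. It remains to choose $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The parameters $T,m,\eta$ in Theorem~\ref{T3} are arbitrary. By translation and parabolic scaling, we may therefore assume that $B$ is the unit ball. With $u_1,u_2,p_1$ constructed in $B$, the function $u=u_2-u_1$ satisfies
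$$
\partial_tu-\Delta u=u_1p_1\ \text{ in }B\times(0,T),\qquad u(\cdot,0)=0,\qquad u=\partial_\nu u=0\ \text{ on }\partial B\times[0,T].
$$
Since $p_1$ vanishes to infinite order on $\partial B$, the equation shows inductively that all derivatives of $u$ vanish there. Thus $u$ and $f=p_1$ extend by zero to smooth functions.

Let $\mathcal E$ be a linear extension operator that is bounded from $C^l(\overline B)$ to $C^l(\overline\Omega)$ for every $l$ \cite{See}. Then $R=1+\mathcal E(u_1-1)$ has the required properties.
\end{proof}

\section{Further application: uniqueness of the potential}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T4}]
Put $f=p_2-p_1$ and $u=u_1-u_2$. Then $\partial_tu-\Delta u+p_2u=u_1f$ and $u(\cdot,0)=0$. Case (b) is therefore Theorem~\ref{T1} with $R=u_1$.

In case (a) we use the series \eqref{Ukt} without its alternating signs, which leads to a wave equation. The reduction of \cite{Kli,IY24} then holds up to an error $O(e^{-c/t})$, and this turns out to be sufficient.

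\emph{Step 1. Approximation by transformed waves.}
Let $g$ be the common boundary temperature and $g_j=\partial_t^jg(\cdot,0)$. Fix a large $l$. The series $\sum_jg_js^{2j}/(2j)!$ converges in $C^l(\partial\Omega)$ for small $s$. Let $G$ be its product with an even cutoff in $s$ that has small support and equals $1$ near $0$. Let $w_i$ solve
$$
\partial_s^2w_i-\Delta w_i+p_iw_i=0\ \text{ in }\Omega\times\R,\qquad w_i|_{\partial\Omega}=G,\qquad(w_i,\partial_sw_i)|_{s=0}=(a,0).
$$
All compatibility conditions hold, because $(\Delta-p_i)^ja=g_j$ on $\partial\Omega$. For $l$ large, $w_i$ is therefore $C^4$ on $\overline\Omega\times\R$. It is even in $s$, and its derivatives up to order four grow at most exponentially. Define
$$
\KK w(t)=(4\pi t)^{-1/2}\int_\R e^{-s^2/4t}w(s)\,ds.
$$
Then $\KK w_i$ solves \eqref{coef} with boundary value $\KK G$.

For all $s\in\R$ and $J\ge1$ we have $|G-\sum_{j<J}g_js^{2j}/(2j)!|\le C^{J+1}s^{2J}$. Since $\KK(s^{2j}/(2j)!)=t^j/j!$, it follows that
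$$
\Big|\KK G-\sum_{j<J}g_j\frac{t^j}{j!}\Big|\le C(CJt)^J.
$$
By Taylor's formula and the Gevrey bound, $g$ satisfies the same estimate. Taking $J$ to be the integer part of $c/t$ gives $|\KK G-g|\le Ce^{-c/t}$. The maximum principle then gives $|\KK w_i-u_i|\le Ce^{-c/t}$ on $\overline\Omega$. By interpolation with the $C^2$ bounds, the same holds for the gradient, with a smaller $c$.

\emph{Step 2. The support of the wave.}
Suppose that $f\not\equiv0$. Fix $x_*\notin\overline\Omega$, and let $\overline B=\overline B(x_*,\rho)$ be the smallest closed ball about $x_*$ that contains $\supp f$. Extend $u$ and $p_i$ by zero to $\R^d$. Then $u$ solves the homogeneous equation outside $\overline B$ and vanishes for large $|x|$. The second paragraph of the proof of Theorem~\ref{T1}, with zero source, shows that $u=0$ outside $\overline B$ for $t\le T/2$.

Let $w=w_1-w_2$. By Step 1, $\KK w=O(e^{-c/t})$ on $\Omega\setminus\overline B$, and $\KK\partial_\nu w=O(e^{-c/t})$ on $\partial\Omega$. On even functions, $\sqrt t\,\KK$ is a Laplace transform in the variable $s^2/4$, with parameter $1/t$. A function whose Laplace transform is $O(e^{-c\xi})$ as $\xi\to+\infty$ vanishes on $(0,c)$; see \cite[Appendix~2]{Sim}. Hence there is $s_1>0$ such that, for $|s|<s_1$, we have $w=0$ on $\Omega\setminus\overline B$ and $w=\partial_\nu w=0$ on $\partial\Omega$.

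It follows that $Z=\partial_s^2w$, extended by zero, belongs to $H^2(\R^d\times(-s_1,s_1))$ and vanishes for $x\notin\overline B$. It satisfies $Z(x,0)=fa$ and $(\partial_s^2-\Delta+p_1)Z=f\,\partial_s^2w_2$. Thus
\begin{equation}\label{Z}
|(\partial_s^2-\Delta)Z|\le C|Z|+C|Z(x,0)|.
\end{equation}

\emph{Step 3. The hyperbolic Bukhgeim--Klibanov argument.}
Put $\zeta=|x-x_*|^2-s^2/2$. Choose $0<\rho_1<\rho_2<\rho$ with $2(\rho^2-\rho_1^2)<s_1^2$. Then $S=\{x\in\overline B,\ \zeta\ge\rho_1^2\}$ is a compact subset of $\{|s|<s_1\}$. The level sets of $\zeta$ are strongly pseudoconvex for $\partial_s^2-\Delta$ on $S$. For $\varphi=e^{\beta\zeta}$ with $\beta$ large, the classical Carleman estimate \cite[Chapter~3]{Isakov} gives
$$
\int e^{2\tau\varphi}\big(\tau|\nabla_{x,s}v|^2+\tau^3v^2\big)\le C\int e^{2\tau\varphi}|(\partial_s^2-\Delta)v|^2
$$
for all large $\tau$ and all $v\in H^2$ supported in $S$.

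Take $v=\chi(\zeta)Z$, where $\chi$ is smooth and nondecreasing, vanishes below $\rho_1^2$, and equals $1$ above $\rho_2^2$. For fixed $x$, both $\chi(\zeta)$ and $\varphi$ are largest at $s=0$. So the last term in \eqref{Z} contributes at most
$$
C\int e^{2\tau\varphi(x,0)}v(x,0)^2\,dx\le C\int e^{2\tau\varphi}\big(|\partial_sv|^2+\tau v^2\big).
$$
This and the term $C|Z|$ are absorbed for large $\tau$. The commutator with $\chi(\zeta)$ is supported in $\{\zeta\le\rho_2^2\}$. Letting $\tau\to\infty$ gives $Z=0$ where $\zeta>\rho_2^2$. At $s=0$ this means that $f=0$ for $|x-x_*|>\rho_2$, which contradicts the choice of $\rho$. Hence $p_1=p_2$.
\end{proof}

\end{document}
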